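\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\teich}{\mathcal{T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\el}{EL}

\begin{document}

\title{No ball in the Teichm\"uller metric is convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a Teichm\"uller space of complex dimension at least $2$, no ball for the Teichm\"uller metric is convex, whatever its center and its radius.
\end{abstract}

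\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $n$ punctures and let $\teich(S)$ be its Teichm\"uller space, with the Teichm\"uller distance $d$. Two points of $\teich(S)$ are joined by exactly one geodesic segment, and a set is \emph{convex} if it contains the segment between any two of its points. Fortier Bourque and Rafi \cite{FBR} proved that some balls fail to be convex as soon as the complex dimension $3g-3+n$ exceeds $1$. We show that they all do.

\begin{thm}\label{thm:main}
Suppose that $3g-3+n>1$. For every $X\in\teich(S)$ and every $r>0$, neither the open ball nor the closed ball of radius $r$ about $X$ is convex.
\end{thm}

The hypothesis is necessary, since in dimension $1$ the space is a hyperbolic plane.

The theorem covers small balls. This contradicts a remark in \cite{FBR}, repeated in \cite{Sagman}, that small balls are convex by Whitehead's theorem \cite{Whitehead}. That theorem concerns smooth Finsler metrics whose unit spheres are positively curved. The Teichm\"uller metric has neither property, and our proof uses directions in which its spheres are flat to second order. The results of those two papers do not depend on the remark.

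\subsection*{Motivation}

Kravetz \cite{Kravetz} claimed that $\teich(S)$ is non-positively curved in the sense of Busemann, which would make every ball convex. Masur \cite{Masur} disproved the claim. Lenzhen and Rafi \cite{LR} later showed that balls are uniformly quasi-convex, so any failure of convexity is of bounded size.

The non-convex balls of \cite{FBR} come from geodesics along which an extremal length has a local maximum. They are obtained by approximating a horoball with balls of growing radius, so the argument gives no control on the center or the radius. In dimensions $2$ and $3$ it also relies on a certified computer calculation. This left room for convexity to hold at small scales, or around well chosen centers. Theorem \ref{thm:main} rules out both, and its proof needs no computer. It does not answer Masur's question of whether the convex hull of a finite set is always compact.

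\subsection*{Sketch of proof}

Call $Y$ a \emph{peak} for $X$ if there is a geodesic through $Y$ along which the distance to $X$ has a strict local maximum at $Y$. We deduce Theorem \ref{thm:main} from the following statement.

\begin{thm}\label{thm:peak}
Suppose that $3g-3+n>1$. Every sphere of positive radius about a point $X\in\teich(S)$ contains a peak for $X$.
\end{thm}

We take $Y$ to be the result of stretching $X$ along the square of an abelian differential, possibly defined on a double cover. Moving the punctures or the zeros while keeping the absolute periods fixed does not increase the distance to $X$ to second order. Along a geodesic tangent to such a motion, the distance is therefore governed by the bending of the geodesic, which we measure by a complex number $s$. Turning the direction through an angle $\theta$ multiplies $s$ by $e^{2i\theta}$. So $Y$ is a peak as soon as $s\neq0$.

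In genus at most $2$, two identities for elliptic functions show that $s\ne0$. In higher genus we argue indirectly. For topological reasons, one of the flat directions is given by a quadratic differential with a multiple zero. There $s$ is not differentiable: splitting $z^2$ into $z^2+a$ contributes a non-zero multiple of $\bar a^2/a$. We show that this singularity forces $Y$ to be a peak.

\subsection*{Related results}

Sagman \cite{Sagman} proved that extremal length can have negative second derivative along a geodesic, and raised the question of whether its low sublevel sets are convex. For non-separating curves in genus at least $3$, we answer this negatively at the end of Section \ref{sec:high}.

Several of our tools have precedents.
\begin{itemize}
\item The effect of multiple zeros and punctures on the regularity of the metric goes back to Royden \cite{Royden}. See also Rees \cite{Rees}. Markovic \cite{Markovic} used a failure of smoothness of this kind to distinguish the Carath\'eodory metric from the Teichm\"uller metric.
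\item The second variation of extremal length was studied in \cite{LiuSu, Miyachi}. Varying a foliation by a function that vanishes near its singularities is a device from \cite{MSS, Sagman}. The expression $u_zu_{\bar z}$ that defines $s$ is the usual quadratic term of a trivial deformation, as in \cite{Li}.
\item In the five-punctured example of \cite{FBR}, the extremal differential at the local maximum has no pole at one of the punctures. Section \ref{sec:low} shows that this configuration always produces a peak.
\end{itemize}

\subsection*{Organization}

Section \ref{sec:prelim} fixes notation. Section \ref{sec:peaks} gives a criterion for a point to be a peak, and Section \ref{sec:split} computes how the quantities in this criterion change when multiple zeros split. Theorem \ref{thm:peak} is proved for $g\geq3$ in Section \ref{sec:high} and for $g\leq 2$ in Section \ref{sec:low}.

\section{Preliminaries}\label{sec:prelim}

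\subsection*{Teichm\"uller geodesics}

We refer to \cite{Gardiner} for this material. For $X\in\teich(S)$, let $\overline X$ be the closed surface obtained by filling in the punctures. Let $Q(X)$ be the space of integrable holomorphic quadratic differentials on $X$, with norm $\|\varphi\|_1=\int|\varphi|$.

For $\varphi\neq0$, the Beltrami differentials $t\bar\varphi/|\varphi|$ with $-1<t<1$ define a geodesic through $X$. By Teichm\"uller's theorem, sending $\varphi$ to the surface defined by $\|\varphi\|_1\bar\varphi/|\varphi|$ is a homeomorphism from the open unit ball of $Q(X)$ onto $\teich(S)$. If $Z\neq X$ is the image of $\varphi$, we call $\varphi/\|\varphi\|_1$ the \emph{initial differential} from $X$ to $Z$. It depends continuously on $Z$.

Lifting through a finite covering of punctured surfaces gives an isometric embedding of Teichm\"uller spaces.

\subsection*{The Reich--Strebel inequality}

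Let $\varphi$ be the initial differential from $X$ to $Z$, and let $F:X\to Z$ be a quasiconformal map compatible with the markings, with Beltrami differential $\nu$. Then \cite{RS, Gardiner}
\begin{equation}\label{eq:RS}
e^{2d(X,Z)}\leq\int_X\frac{\big|1+\nu\varphi/|\varphi|\big|^2}{1-|\nu|^2}\,|\varphi|.
\end{equation}
The right-hand side is the Dirichlet integral over $Z$ of the push-forward by $F$ of the real $1$--form $\im\sqrt\varphi$, which is defined locally up to sign.

\subsection*{The Beurling transform}

Let $\alpha$ be a holomorphic $1$--form of area $1$ on $\overline Y$. Away from its zeros we use coordinates $z=x+iy$ with $\alpha=dz$. Unless stated otherwise, integrals of functions are taken with respect to $dx\,dy$, and $\|\cdot\|$ is the $L^2$ norm.

By the Hodge decomposition, every $\mu\in L^2$ is an orthogonal sum
$$
\mu=u_{\bar z}+\bar\gamma,
$$
where $u\in W^{1,2}(\overline Y)$ and $\gamma\alpha$ is a holomorphic $1$--form. Put $T\mu=u_z$. By Stokes' theorem, $\|T\mu\|\leq\|\mu\|$ and the bilinear form $\int\nu\,T\mu$ is symmetric. If $\mu$ is bounded, then $u\in W^{1,q}(\overline Y)$ for all $q<\infty$.

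We write $T_0$ for the Beurling transform of the plane. It sends $v_{\bar z}$ to $v_z$ for $v\in C_c^\infty(\CC)$, and it is bounded on $L^q(\CC)$ for $1<q<\infty$ \cite{AIM}.

For a non-zero $\psi\in Q(Y)$, set $f=\psi/\alpha^2$ and $\mu_\psi=\bar f/|f|$. This is the Beltrami differential $\bar\psi/|\psi|$ written in the coordinate $z$. Let $\gamma(\psi)$ be the function $\gamma$ in its decomposition, and define
$$
m(\psi)=\int\mu_\psi,\qquad s(\psi)=\int\mu_\psi\,T\mu_\psi .
$$
Note that $m(\psi)=0$ if $\gamma(\psi)=0$. Replacing $\psi$ by $e^{-i\theta}\psi$ multiplies $m$ by $e^{i\theta}$ and $s$ by $e^{2i\theta}$, and does not change $\|\gamma\|$.

\subsection*{Interpolation}

Let $E$ be an effective divisor on a closed surface of genus $g\geq2$. Suppose that $\deg E\leq 2g-2$ and that $E$ is not canonical. By the Riemann--Roch theorem, the jet of a holomorphic quadratic differential along $E$ can then be prescribed freely. For $g\geq3$ this applies to every $E$ of degree $2$.

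\section{Peaks}\label{sec:peaks}

We first check that Theorem \ref{thm:peak} implies Theorem \ref{thm:main}.

\begin{lem}\label{lem:peak}
If $Y$ is a peak for $X$ and $r=d(X,Y)$, then neither the open nor the closed ball of radius $r$ about $X$ is convex.
\end{lem}

\begin{proof}
The point $Y$ lies on a segment whose endpoints $Y_-$ and $Y_+$ are in the open ball. Take $Y'$ near $Y$ with $d(X,Y')>r$. Extend the segment from $Y_-$ to $Y'$ until it has length $d(Y_-,Y_+)$. By Teichm\"uller's theorem it ends near $Y_+$, hence in the open ball. This segment leaves the closed ball.
\end{proof}

For the rest of this section, $\overline X$ has genus at least $1$ and $\alpha_X$ is a holomorphic $1$--form of area $1$ on $\overline X$. Fix $r>0$ and put $K=e^{2r}$. Let $Y$ be the same marked surface with the complex structure in which
$$
\alpha=K^{1/2}\re\alpha_X+iK^{-1/2}\im\alpha_X
$$
is holomorphic. Then $d(X,Y)=r$, the initial differential from $X$ to $Y$ is $\alpha_X^2$, and $\alpha$ and $\alpha_X$ have the same area form.

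\begin{prop}\label{prop:criterion}
There is a constant $C>0$, depending only on $(X,\alpha_X,r)$, with the following property. Let $\psi\in Q(Y)$ be non-zero, and let $Y_t$ be the geodesic defined by $t\mu_\psi$. If
$$
\re m(\psi)=0\quad\text{and}\quad\re s(\psi)<-C\|\gamma(\psi)\|^2,
$$
then $d(X,Y_t)<r$ for all small $t\neq0$.
\end{prop}

\begin{proof}
Write $\mu=\mu_\psi=u_{\bar z}+\bar\gamma$ and $u=u_1+iu_2$ with $u_1,u_2$ real. Fix $\eps>0$. Points have zero capacity, so there is a smooth real function $h$ that vanishes near the punctures and the zeros of $\alpha$ and satisfies $\|(h-u_2)_{\bar z}\|\leq\eps$. Put
$$
\varrho=\mu-ih_{\bar z},\qquad \varrho_0=(u_1)_{\bar z}+\bar\gamma,
$$
so that $\|\varrho-\varrho_0\|\leq\eps$. Suppose that $d(X,Y_t)\geq r$ along a sequence of non-zero $t$ tending to $0$. We work along this sequence.

\smallskip\noindent\emph{Step 1: an upper bound for the distance.}
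Let $\varphi_t$ be the initial differential from $X$ to $Y_t$, so that $\varphi_t\to\alpha_X^2$. Write $\varphi_t/\alpha_X^2=(a+ib)^2$ with $a\geq0$, and put $\zeta=a+ib/K$. Then $\int(a^2+b^2)=1$, and
$$
\xi=\im(\zeta\alpha)=\pm K^{-1/2}\im\sqrt{\varphi_t}.
$$
Near the support of $h$, the form $\xi$ is closed and tends to $dy$. For small $t$, the forms $\xi+\tau t\,dh$ with $0\leq \tau\leq1$ are thus positive on $\partial_y$ there. The flow of the time-dependent vector field $-th\,\partial_y/(\xi+\tau t\,dh)(\partial_y)$ is an isotopy that carries $\xi$ to
$$
\xi+t\,dh=\im\big((\zeta+2ith_z)\alpha\big).
$$
Apply \eqref{eq:RS} to the end of this isotopy, viewed as a map from $X$ to $Y_t$. Since $|\mu|=1$, we get
$$
1\leq\frac{e^{2d(X,Y_t)}}{K}\leq\int\frac{(1+t^2)|\zeta+2ith_z|^2+2t\re\big(\mu(\zeta+2ith_z)^2\big)}{1-t^2}.
$$
We expand, using $\int|\zeta|^2=1-(1-K^{-2})\int b^2$, $\int h_z=0$ and $\re\int\mu=0$. The result is
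\begin{equation}\label{eq:expand}
(1-K^{-2})\int b^2\leq 2t\re\int\big(\mu(\zeta^2-1)+2ih_z(\bar\zeta-1)\big)+t^2\big(4\|\varrho\|^2-2\big)+o(t^2).
\end{equation}

\smallskip\noindent\emph{Step 2: passing to the limit.}
Let $\sigma=\|\varphi_t-\alpha_X^2\|_1$. The map $(a+ib)^2\mapsto(a+ib/K)^2$ is positively homogeneous and smooth away from $0$, hence Lipschitz. So $|\zeta^2-1|$ is at most a constant times $|\varphi_t/\alpha_X^2-1|$. Also $\zeta-1=O(\sigma)$ on the support of $h$. Thus \eqref{eq:expand} gives $\int b^2=O(|t|\sigma+t^2)$.

We claim that $\sigma=O(|t|)$. If not, then along a subsequence $\int b^2=o(\sigma^2)$ and $(\varphi_t-\alpha_X^2)/\sigma$ has a non-zero limit. By Fatou's lemma, this limit is a real multiple of $\alpha_X^2$. That is impossible because $\|\varphi_t\|_1=1$.

We may therefore assume that $(\varphi_t-\alpha_X^2)/t$ converges. Write the limit as $2\alpha_X\beta$ with $\beta$ a meromorphic $1$--form, and put
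$$
\beta/\alpha_X=\dot a+i\dot b,\qquad \dot\zeta=\dot a+i\dot b/K.
$$
Divide \eqref{eq:expand} by $t^2$. Fatou's lemma on the left and dominated convergence on the right give
\begin{equation}\label{eq:limit}
(1-K^{-2})\int\dot b^2\leq4\re\int\dot\zeta\varrho+4\|\varrho\|^2-2 .
\end{equation}
In particular $\int\dot b^2<\infty$. At a pole of $\beta$ the function $\beta/\alpha_X$ also has a pole, so $\dot b^2$ is comparable to $|\beta/\alpha_X|^2$ on a sector and the integral diverges. Hence $\beta$ is holomorphic on $\overline X$.

The normalization $\|\varphi_t\|_1=1$ gives $\int\dot a=0$. On the finite-dimensional real vector space of holomorphic forms with this property, $\dot b$ vanishes identically only if $\beta=0$. So the left side of \eqref{eq:limit} is at least $c\|\dot\zeta\|^2$, where $c>0$ depends only on $(X,\alpha_X,r)$.

\smallskip\noindent\emph{Step 3: conclusion.}
The form $\im(\dot\zeta\alpha)=K^{-1/2}\im\beta$ is closed, so
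$$
2\re\int\dot\zeta\,(u_1)_{\bar z}=\int du_1\wedge\im(\dot\zeta\alpha)=0 .
$$
Therefore $\re\int\dot\zeta\varrho\leq(\|\gamma\|+\eps)\|\dot\zeta\|$, and \eqref{eq:limit} yields
$$
0\leq\frac4c(\|\gamma\|+\eps)^2+4\|\varrho\|^2-2 .
$$
By Stokes' theorem, $\int(u_1)_z(u_2)_{\bar z}$ is real. It follows that
$$
1=\|(u_1)_{\bar z}\|^2+\|(u_2)_{\bar z}\|^2+\|\gamma\|^2,\qquad
\re s(\psi)=\|(u_1)_{\bar z}\|^2-\|(u_2)_{\bar z}\|^2 .
$$
Hence $4\|\varrho_0\|^2-2=2\re s(\psi)+2\|\gamma\|^2$. Letting $\eps\to0$ gives $\re s(\psi)\geq-(1+2/c)\|\gamma\|^2$. So $C=1+2/c$ works.
\end{proof}

\begin{cor}\label{cor:criterion}
Suppose that $Y$ is not a peak for $X$. Then every non-zero $\psi\in Q(Y)$ satisfies
\begin{equation}\label{eq:star}
\re\big(s(\psi)\,\overline{m(\psi)}^{\,2}\big)\leq C\|\gamma(\psi)\|^2\,|m(\psi)|^2 .
\end{equation}
Moreover, $s(\psi)=0$ whenever $\gamma(\psi)=0$.
\end{cor}

\begin{proof}
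If \eqref{eq:star} fails, then $m\neq0$. Multiplying $\mu_\psi$ by $i\bar m/|m|$ makes $m$ imaginary and replaces $s$ by $-s\bar m^2/|m|^2$, so Proposition \ref{prop:criterion} applies. If $\gamma=0$ and $s\neq0$, then $m=0$, and we can rotate $\psi$ to make $s$ negative.
\end{proof}

\section{Splitting multiple zeros}\label{sec:split}

In this section we expand $m$ and $s$ near a differential with multiple zeros. The singularity that we are after is the following.

\begin{defn}
A function $F$ defined near $0\in\CC$ has a \emph{kink of strength $\kappa\in\CC$} if there are real-linear maps $\ell_1,\ell_2:\CC\to\CC$ such that
$$
F(\tau)=F(0)+\kappa\,\bar\tau^2/\tau+\ell_1(\tau)\log|\tau|+\ell_2(\tau)+o(|\tau|)
$$
as $\tau\to0$ along each ray.
\end{defn}

\begin{lem}\label{lem:kink}
\begin{enumerate}
\item If $F$ has a kink of non-zero strength, then $\re F$ does not have a local maximum at $0$.
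\item If $\ell:\CC\to\CC$ is real-linear and $\re(\tau^2\ell(\tau))\leq0$ for all $\tau$, then $\ell=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), a local maximum would give
$$
\re\big(\kappa\bar\omega^3+\ell_1(\omega)\log t+\ell_2(\omega)\big)\leq o(1)\quad\text{as }t\to0^+
$$
for every $\omega$ of modulus $1$. The left side is odd in $\omega$, so it tends to $0$. Hence $\re(\kappa\bar\omega^3+\ell_2(\omega))=0$ for all $\omega$, and comparing Fourier coefficients gives $\kappa=0$.

In (2) the function is odd, so it vanishes. Write $\ell(\tau)=c\tau+c'\bar\tau$ and compare Fourier coefficients again.
\end{proof}

\subsection{The local model}

Let $p=z^k+wz^{k-2}+\cdots$ be a monic polynomial of degree $k\geq2$ whose roots sum to zero. Put
$$
\mu_p=\frac{\bar p}{|p|},\qquad\mu_k=\frac{\bar z^k}{|z|^k},\qquad\nu_p=\mu_p-\mu_k .
$$
At infinity,
\begin{equation}\label{eq:tail}
\nu_p=\frac{\mu_k}2\Big(\frac{\bar w}{\bar z^2}-\frac w{z^2}\Big)+O(|z|^{-3}).
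\end{equation}
The Lipschitz function $V_k=\frac2{k+2}\bar z\mu_k$ satisfies $(V_k)_{\bar z}=\mu_k$, and its other derivative is $W_k=(V_k)_z=-\frac k{k+2}\mu_k\bar z/z$. Define
$$
A(p)=2\int_\CC\nu_pW_k+\int_\CC\nu_p\,T_0\nu_p,\qquad M(p)=\int_\CC\nu_p\quad(k\geq3).
$$
Here integrals over $\CC$ are limits over the disks $|z|<R$. They exist because the leading term in \eqref{eq:tail} has mean zero on circles when $k\geq3$, and so does its product with $W_k$ when $k\geq2$.

The function $G_p=W_k+T_0\nu_p$ is the $z$--derivative of a solution of $V_{\bar z}=\mu_p$. For $\tau\in\CC$, the symmetry of $T_0$ gives
\begin{equation}\label{eq:diffA}
A(p+\tau)-A(p)=2\int_\CC\nu\,G_p+\int_\CC\nu\,T_0\nu,\qquad\text{where }\nu=\mu_{p+\tau}-\mu_p .
\end{equation}

\begin{lem}\label{lem:model}
\begin{enumerate}
\item If $|\omega|=1$ and $p^\omega(z)=\omega^kp(z/\omega)$, then $A(p^\omega)=\omega^{-2k-2}A(p)$ and $M(p^\omega)=\omega^{-k}M(p)$.
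\item For $k\geq3$, the map $b\mapsto M(p+b)$ is injective.
\item For $a\neq0$, we have $A(z^2+a)=\frac\pi8\,\bar a^2/a$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is a change of variables. Indeed $\nu_{p^\omega}(z)=\omega^{-k}\nu_p(z/\omega)$, $W_k(z/\omega)=\omega^{k+2}W_k(z)$, and $T_0[\nu(\cdot/\omega)]=\omega^{-2}(T_0\nu)(\cdot/\omega)$.

For (2), let $b\neq b'$ and let $\theta$ be the angle between $p+b$ and $p+b'$. Then
$$
\re\big((b'-b)(\mu_{p+b'}-\mu_{p+b})\big)=(|p+b|+|p+b'|)(1-\cos\theta),
$$
which is positive almost everywhere. Now integrate.

For (3), part (1) and rescaling show that $A(z^2+a)=\kappa\,\bar a^2/a$ for some $\kappa$. Take $p=z^2-1$ and differentiate with respect to $\bar\tau$ in \eqref{eq:diffA}. The linear part of $\nu$ is $\frac12(\bar\tau/|p|-\tau\mu_p/p)$ and $\|\nu\|^2=o(|\tau|)$, so
$$
2\kappa=\int_\CC G_p/|p| .
$$
Put $z=\cosh v$ and
$$
U=\tfrac14\sinh2\bar v-\re v,\qquad V=U/\sinh v .
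$$
Then $V$ is a continuous function of $z$, it satisfies $V_{\bar z}=\mu_p$, and $V-V_2\to0$ at infinity. So $V-V_2$ is the Cauchy transform of $\nu_p$, and
$$
G_p=V_z=-\frac1{2\sinh^2v}-U\,\frac{\cosh v}{\sinh^3v}.
$$
The measure $dx\,dy/|p|$ is Lebesgue measure on the half-strip $\re v>0$, $0\leq\im v<2\pi$. Both $1/\sinh^2v$ and $\cosh v/\sinh^3v$ are power series in $e^{-2v}$ with first term $4e^{-2v}$. When we average over $\im v$, the only surviving product is that of this first term with the term $-\frac18e^{-2\bar v}$ of $U$. So the average of $G_p$ is $\frac12e^{-4\re v}$, and $2\kappa=\pi/4$. Exhausting the plane by the ellipses $\re v<\text{const}$ instead of disks does not affect the limit, since the integrand is $O(|z|^{-2})$.
\end{proof}

\subsection{The expansion}

Let $\psi$ be a non-zero holomorphic quadratic differential on $\overline Y$ whose multiple zeros $z_1,\dots,z_l$ are not zeros of $\alpha$. In the flat coordinate centered at $z_j$, write
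$$
\psi/\alpha^2=c_jz^{k_j}+\cdots,\qquad e_j=\bar c_j/|c_j| .
$$
Consider holomorphic differentials $\psi_\rho=\psi+\rho^2\varphi+O(\rho^3)$ with $\rho\to0^+$. Assume that for each $j$, locally uniformly in $z$,
\begin{equation}\label{eq:rescale}
\frac{(\psi_\rho/\alpha^2)(\rho z)}{c_j\rho^{k_j}}\longrightarrow p_j(z).
\end{equation}
Then $p_j=z^{k_j}+w_jz^{k_j-2}+\cdots$ is a polynomial as above, and $\varphi/\alpha^2=c_jw_jz^{k_j-2}+\cdots$. Put
$$
M_j=M(p_j)\ \text{ if }k_j\geq3,\qquad M_j=\frac\pi2\,\bar w_j\log\frac1{\rho^2|w_j|}\ \text{ if }k_j=2,
$$
where the last expression means $0$ if $w_j=0$.

\begin{prop}\label{prop:expansion}
There are constants $\theta_j$ and real-linear functions $\ell,\ell'$, depending only on $\psi$, such that
\begin{align*}
\|\gamma(\psi_\rho)-\gamma(\psi)\|&=O(\rho^2|\log\rho|),\\
m(\psi_\rho)-m(\psi)&=\rho^2\Big(\sum_je_jM_j+\ell(\varphi)+o(1)\Big),\\
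s(\psi_\rho)-s(\psi)&=\rho^2\Big(\sum_j\big(e_j^2A(p_j)+\theta_jM_j\big)+\ell'(\varphi)+o(1)\Big).
\end{align*}
Suppose that all $k_j$ equal $2$ and $\psi_\rho=\psi+\rho^2\varphi$. Then the estimates are uniform, and $\theta_j,\ell,\ell'$ are bounded, when $\varphi$ ranges over a bounded set and $\psi$ over a compact set of such differentials with fixed multiplicities.
\end{prop}

\begin{proof}
Put $\mu=\mu_\psi$, $\nu=\mu_{\psi_\rho}-\mu$, $\eta=(\psi_\rho-\psi)/\psi$ and $\dot\mu=-i\mu\im(\varphi/\psi)$. Since $\mu_{\psi_\rho}=\mu\,e^{-i\arg(1+\eta)}$, we have pointwise
$$
\nu=O(\min(1,|\eta|)),\qquad\nu+i\mu\im\eta=O(\min(|\eta|,|\eta|^2)).
$$
Fix disjoint coordinate disks $|z|<\delta$ about the $z_j$ that contain no other zeros. We need three estimates.

\begin{enumerate}
\item[(a)] By \eqref{eq:rescale}, $\nu(\rho z)\to e_j\nu_{p_j}(z)$ boundedly and almost everywhere.
\item[(b)] For $q\leq k_j-3$, the coefficient of $z^q$ in $(\psi_\rho-\psi)/\alpha^2$ is $O(\rho^{k_j-q})$, again by \eqref{eq:rescale}. Hence for $\rho\leq|z|\leq\delta$,
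$$
\nu=O(\rho^2/|z|^2),\qquad\nu-\rho^2\dot\mu=O(\rho^3/|z|^3),
$$
and moreover
$$
\dot\mu=\frac{e_j\mu_{k_j}}2\Big(\frac{\bar w_j}{\bar z^2}-\frac{w_j}{z^2}\Big)+O(1/|z|).
$$
\item[(c)] Outside the disks, $\eta/\rho^2$ converges and has at most simple poles. On that region, with respect to a smooth area form, $\nu$ has $L^2$ norm $o(\rho)$ and $\nu-\rho^2\dot\mu$ has $L^{4/3}$ norm $o(\rho^2)$.
\end{enumerate}
These show that $\nu$ has $L^1$ norm $O(\rho^2|\log\rho|)$. The bound on $\gamma$ follows, since $\gamma$ is determined by the integrals of $\mu\bar\alpha$ against holomorphic $1$--forms. For the other two quantities we use
$$
m(\psi_\rho)-m(\psi)=\int\nu,\qquad s(\psi_\rho)-s(\psi)=2\int\nu\,T\mu+\int\nu\,T\nu .
$$

\smallskip\noindent\emph{The terms linear in $\nu$.}
Near $z_j$ we have $\mu=J\mu_{k_j}$ with $J$ smooth and $J(0)=e_j$. The $\bar z$--derivative of $u-JV_{k_j}$ is $-V_{k_j}J_{\bar z}-\bar\gamma$, which is Lipschitz. So its $z$--derivative is H\"older continuous of exponent $1/2$. This defines a constant $\theta_j$ such that
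$$
2T\mu=2e_jW_{k_j}+\theta_j+O(|z|^{1/2}).
$$
Let $G$ be either $1$ or $2T\mu$. Let $G_j$ be its leading part at $z_j$, namely $1$ or $2e_jW_{k_j}+\theta_j$. The measure $G\,dx\,dy$ has an $L^4$ density with respect to a smooth area form. Let $\Omega$ be the complement of the disks $|z|<R\rho$, where $R\geq1$ is fixed. By (a), (b) and (c),
$$
\rho^{-2}\int\nu G=\sum_je_j\int_{|z|<R}\nu_{p_j}G_j+\int_\Omega\dot\mu\,G+O(1/R)+o(1).
$$
By (b), the product $\dot\mu G$ is integrable near $z_j$ apart from a term homogeneous of degree $-2$. This term has mean zero on circles, except when $k_j=2$. In that case its mean is $\frac12e_jg_j\bar w_j/|z|^2$, where $g_j\in\{1,\theta_j\}$ is the constant part of $G_j$. Therefore
$$
\int_\Omega\dot\mu\,G=\sum_{k_j=2}\pi e_jg_j\bar w_j\log\frac1{R\rho}+(\text{real-linear in }\varphi)+o(1).
$$
On the other hand, if $k_j=2$, then \eqref{eq:tail} and a change of variables give
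$$
\int_{|z|<R}\nu_{p_j}=\bar w_j\Big(\pi\log\frac R{|w_j|^{1/2}}+\text{const}\Big)+O(1/R).
$$
The two logarithms add up to $e_jg_jM_j$. Let $\rho\to0$ and then $R\to\infty$. After renaming $e_j\theta_j$ as $\theta_j$, we obtain all the stated terms except $e_j^2\int\nu_{p_j}T_0\nu_{p_j}$.

\smallskip\noindent\emph{The quadratic term.}
By (a), (b) and (c), the function $\nu$ differs by $o(\rho)$ in $L^2$ from the sum of the functions $e_j\nu_{p_j}(z/\rho)$, each restricted to its disk. Approximate $\nu_{p_j}$ in $L^2(\CC)$ by $v_{\bar z}$ with $v\in C_c^\infty(\CC)$. For small $\rho$, the operators $T$ and $T_0$ both send $v_{\bar z}(z/\rho)$ to $v_z(z/\rho)$, and different $j$ give disjoint supports. Both operators have norm at most $1$ on $L^2$. Hence
$$
\rho^{-2}\int\nu\,T\nu\longrightarrow\sum_je_j^2\int_\CC\nu_{p_j}T_0\nu_{p_j}.
$$

Finally, the constants above depend only on the distances between zeros, on lower bounds for the leading coefficients at the zeros, and on upper bounds for $\psi$ and $\varphi$. The functions $\nu_{z^2+w}$ with $w$ bounded form a precompact family in $L^2(\CC)$. This gives the uniformity.
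\end{proof}

The same computation applies inside the local model.

\begin{lem}\label{lem:nested}
Let $p$ be a polynomial as above, of degree $k\geq3$, with one double root and all other roots simple. Then $\tau\mapsto A(p+\tau)$ has a kink of non-zero strength, and $\tau\mapsto M(p+\tau)$ has a kink of strength zero.
\end{lem}

\begin{proof}
We have \eqref{eq:diffA} and $M(p+\tau)-M(p)=\int\nu$. Repeat the previous proof on $(\CC,dz)$, with $\psi=p\,dz^2$, $\rho^2=|\tau|$, $\varphi=(\tau/|\tau|)\,dz^2$, and $G_p$ in place of $T\mu$.

Only infinity needs attention. There $\nu=O(|\tau||z|^{-k})$ and $\nu-\rho^2\dot\mu=O(|\tau|^2|z|^{-2k})$, while $G_p\in L^\infty+L^4$. Since $k\geq3$, infinity contributes only real-linear terms and $o(|\tau|)$.

If $p=c(z-z_1)^2+\cdots$ at the double root, then $w_1=\tau/(c|\tau|)$. The term $\rho^2M_1$ has a kink of strength zero. By Lemma \ref{lem:model}(3), the term $\rho^2e_1^2A(z^2+w_1)$ is a non-zero multiple of $\bar\tau^2/\tau$.
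\end{proof}

\section{Genus at least three}\label{sec:high}

Let $g\geq3$. Every closed Riemann surface of positive genus has an odd theta characteristic \cite{Mumford}. So $\overline X$ carries a holomorphic $1$--form $\alpha_X$ of area $1$ whose zeros all have even order. The corresponding form $\alpha$ on $\overline Y$ has zeros of the same orders. Theorem \ref{thm:peak} for $g\geq3$ therefore follows from the next result.

\begin{thm}\label{thm:high}
If $g\geq3$ and $\alpha$ has no simple zero, then $Y$ is a peak for $X$.
\end{thm}

The punctures play no further role, since we only use the space $Q$ of differentials that are holomorphic on $\overline Y$.

\subsection{Colliding zeros}

\begin{lem}\label{lem:collide}
There is a convergent sequence $\psi_n\to\psi$ in $Q\setminus\{0\}$ such that
\begin{enumerate}
\item $\gamma(\psi_n)=\gamma(\psi)=0$;
\item no multiple zero of $\psi$ is a zero of $\alpha$;
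\item each $\psi_n$ has more distinct zeros than $\psi$.
\end{enumerate}
In particular, $\psi$ has a multiple zero.
\end{lem}

\begin{proof}
Let $Q_0\subset Q$ consist of the products $\alpha\beta$ with $\beta$ a holomorphic $1$--form. The $L^1$ norm on $Q$ is strictly convex, so each non-zero class $v\in Q/Q_0$ has a unique representative $\psi(v)$ of least norm. The map $v\mapsto\psi(v)$ is continuous and commutes with multiplication by complex scalars. Differentiating the norm along $Q_0$ gives $\int\mu_{\psi(v)}\,\beta/\alpha=0$ for all $\beta$. This says that $\gamma(\psi(v))=0$.

Let $y$ be a zero of $\alpha$. By interpolation, the differentials that vanish twice at $y$ form a subspace of codimension $2$. This subspace contains $Q_0$, because $y$ is a multiple zero of $\alpha$. Now $Q/Q_0$ has dimension $2g-3\geq3$. A generic complex $2$--plane $P\subset Q/Q_0$ meets each of these finitely many subspaces only at $0$. So $\psi(v)$ satisfies (2) for all $v\in P\setminus\{0\}$.

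Suppose that the number of distinct zeros of $\psi(v)$ is constant on $P\setminus\{0\}$. Then the zeros form a covering of the sphere $\PP(P)$, and this covering is trivial. Choose a sheet. It gives a continuous map $\PP(P)\to\overline Y$ that selects a zero of some constant order $k$. Lift this map to the unit disk, viewed as the universal cover of $\overline Y$. The $k$th Taylor coefficient of the lift of $\psi(v)$ at the chosen point defines a continuous map $P\setminus\{0\}\to\CC\setminus\{0\}$ that is homogeneous of degree $1$. This is impossible, since $P\setminus\{0\}$ is simply connected.

The number of distinct zeros is thus not locally constant. As it is lower semicontinuous, the lemma follows.
\end{proof}

We now prove Theorem \ref{thm:high} by contradiction. Assume that $Y$ is not a peak, so that Corollary \ref{cor:criterion} applies. Take $\psi_n\to\psi$ from Lemma \ref{lem:collide}. Then $\gamma$, $m$ and $s$ all vanish at $\psi$ and at each $\psi_n$. We use the notation of Proposition \ref{prop:expansion} and distinguish three cases, according to the multiple zeros of $\psi$.

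\subsection{Several double zeros}

Suppose that $l\geq2$ and that every $k_j$ equals $2$. For $\varphi\in Q$, take $\psi_\rho=\psi+\rho^2\varphi$. Then $p_j=z^2+w_j$, where $w_j=(\varphi/\alpha^2)(z_j)/c_j$ is a linear function of $\varphi$. Define
$$
\lambda(\varphi)=\sum_j\bar e_jw_j,\qquad\Theta(\varphi)=\sum_j\theta_j\bar w_j,
$$
$$
N(\varphi)=\sum_j\Big(\frac\pi8e_j^2\frac{\bar w_j^2}{w_j}-\frac\pi2\theta_j\bar w_j\log|w_j|\Big)+\ell'(\varphi).
$$
The functional $\lambda$ is non-zero, since $\lambda(\alpha^2)=\sum1/|c_j|$. Proposition \ref{prop:expansion} gives $\|\gamma(\psi_\rho)\|^2=o(\rho^2)$ and
\begin{align*}
m(\psi_\rho)&=\pi\rho^2|\log\rho|\,\big(\overline{\lambda(\varphi)}+o(1)\big),\\
s(\psi_\rho)&=\rho^2\big(\pi|\log\rho|\,\Theta(\varphi)+N(\varphi)+o(1)\big).
\end{align*}
So \eqref{eq:star} implies that $\re(\Theta\lambda^2)\leq0$ on $Q$. Lemma \ref{lem:kink}(2), applied on each complex line, gives $\Theta\lambda^2=0$. Hence $\Theta=0$. Now \eqref{eq:star} implies that $\re(N\lambda^2)\leq0$. This function is odd, so it vanishes identically.

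By interpolation, no two of the functionals $w_j$ are proportional. After relabeling, $\lambda$ is not a multiple of $w_1$. So we can choose $\varphi$ with $w_1=0$, $\lambda\neq0$, and $w_j\neq0$ for all $j\geq2$. Then $\tau\mapsto(N\lambda^2)(\varphi+\tau\alpha^2)$ has a kink of non-zero strength, and its real part is constant. This contradicts Lemma \ref{lem:kink}(1).

\subsection{One double zero}

Suppose that $l=1$ and $k_1=2$. Here we use the sequence $\psi_n$, whose zeros are all simple. For large $n$, the function $\psi_n/\alpha^2$ has a unique critical point near $z_1$. Its critical value $\eps_n$ is non-zero and tends to $0$. The differentials $\psi_n^0=\psi_n-\eps_n\alpha^2$ tend to $\psi$ and have the same multiplicities as $\psi$. Passing to a subsequence, we may assume that $\eps_n/|\eps_n|\to\omega$.

For $\tau\in\CC\setminus\{0,-1\}$, consider
$$
\psi_{n,\tau}=\psi_n+\tau\eps_n\alpha^2=\psi_n^0+(1+\tau)\eps_n\alpha^2 .
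$$
Apply the uniform version of Proposition \ref{prop:expansion} at $\psi_n^0$, with $\rho^2=|\eps_n|$, to both $\psi_{n,\tau}$ and $\psi_n$. Subtract the results, and recall that $\gamma$, $m$ and $s$ vanish at $\psi_n$. We get $\|\gamma(\psi_{n,\tau})\|^2=o(|\eps_n|)$ and
\begin{align*}
m(\psi_{n,\tau})&=\frac{\pi}{2|c_1|}\,|\eps_n|\log\frac1{|\eps_n|}\,\big(\bar\omega\bar\tau+o(1)\big),\\
\omega^2s(\psi_{n,\tau})&=|\eps_n|\big(N(\tau)+\ell_n(\tau)+o(1)\big)
\end{align*}
along a further subsequence. Here the maps $\ell_n$ are real-linear, and
$$
N(\tau)=\kappa\Big(\frac{(1+\bar\tau)^2}{1+\tau}-1\Big)+\vartheta\,(1+\bar\tau)\log|1+\tau|
$$
for some constants $\kappa\neq0$ and $\vartheta$.

If the $\ell_n$ were unbounded, we could divide \eqref{eq:star} by their norms and pass to a limit. This would give a non-zero real-linear map violating Lemma \ref{lem:kink}(2). So we may assume that $\ell_n\to\ell_\infty$. Then \eqref{eq:star} gives
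$$
\re\big(\tau^2(N(\tau)+\ell_\infty(\tau))\big)\leq0\qquad\text{for all }\tau\neq-1.
$$
Let $\tau\to\infty$ along rays. The logarithmic term dominates, so $\vartheta=0$ by Lemma \ref{lem:kink}(2). Next let $\tau\to0$ along rays. The same lemma shows that $\ell_\infty$ cancels the linear part $\kappa(2\bar\tau-\tau)$ of $N$. What remains is
$$
N(\tau)+\ell_\infty(\tau)=\kappa\,\frac{(\bar\tau-\tau)^2}{1+\tau}=-4\kappa\,\frac{(\im\tau)^2}{1+\tau}.
$$
Hence $\re\big(\kappa\tau^2/(1+\tau)\big)\geq0$ for all non-real $\tau$. This fails for small $\tau$ of suitable argument.

\subsection{A zero of higher order}

Suppose that $k=\max_jk_j\geq3$, say $k=k_1$. Let $Z$ be the divisor of $\psi$, and put
$$
E=z_1+\sum_{k_j\geq k-1}z_j ,
$$
so that $z_1$ appears twice in $E$. Then $2E\leq Z+z_1$, which gives $\deg E\leq2g-2$.

We check that $E$ is not canonical. If it were, $Z+z_1-2E$ would be a single point linearly equivalent to $z_1$, hence equal to $z_1$. So $Z=2E$. This forces $k=4$, and then $E=2z_1$, because any other point of $E$ would be a zero of order at least $3$. Thus $g=2$, a contradiction.

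By interpolation, there are $\varphi_0,\varphi_1\in Q$ that vanish at every $z_j\neq z_1$ with $k_j\geq k-1$, and such that near $z_1$
$$
\varphi_0/\alpha^2=c_1+O(z),\qquad\varphi_1/\alpha^2=c_1z+O(z^2).
$$
For $a,b\in\CC$, take
$$
\psi_\rho=\psi+\rho^{k-1}a\varphi_1+\rho^kb\varphi_0 .
$$
Then \eqref{eq:rescale} holds, with the following limits:
\begin{itemize}
\item $p_1=z^k+az+b$;
\item $p_j=z^k+d_jaz$ at the other zeros of order $k$, for some constants $d_j$;
\item $p_j=z^{k_j}$ at the multiple zeros of lower order.
\end{itemize}
The differential $\varphi$ of Proposition \ref{prop:expansion} is $a\varphi_1$ if $k=3$, and is $0$ otherwise. So $\rho^{-2}m(\psi_\rho)$ and $\rho^{-2}s(\psi_\rho)$ converge to
\begin{align*}
\mathsf m(a,b)&=\sum_{k_j=k}e_jM(p_j)+\ell(\varphi),\\
\mathsf s(a,b)&=\sum_{k_j=k}\big(e_j^2A(p_j)+\theta_jM(p_j)\big)+\ell'(\varphi).
\end{align*}
Dividing \eqref{eq:star} by $\rho^6$ and passing to the limit gives
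\begin{equation}\label{eq:limitstar}
\re\big(\mathsf s\,\overline{\mathsf m}^{\,2}\big)\leq0\quad\text{on }\CC^2 .
\end{equation}

Take $a=1$. There are $k-1\geq2$ values of $b$ for which $p_1$ has a multiple root. For each of them, $p_1$ has one double root and its other roots are simple. Only $p_1$ depends on $b$. So by Lemma \ref{lem:model}(2), one of these values, say $b_0$, satisfies $\sum_{k_j=k}e_jM(p_j)\neq0$.

Restrict to the circle $(a,b)=(\omega^{k-1},\omega^kb_0)$ with $|\omega|=1$, along which each $p_j$ becomes $p_j^\omega$. By Lemma \ref{lem:model}(1), the functions $\mathsf m$ and $\mathsf s$ are Laurent polynomials in $\omega$. The coefficient of $\omega^{-k}$ in $\mathsf m$ is non-zero. The exponents that can occur are as follows.
$$
\begin{array}{c|c|c|c}
 &\mathsf m&\overline{\mathsf m}^{\,2}&\mathsf s\\ \hline
k\geq4&-k&2k&-2k-2,\ -k\\
k=3&-3,\ \pm2&6,\ 5,\ 1,\ 0,\ \pm4&-8,\ -3,\ \pm2
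\end{array}
$$
In both cases $\mathsf s\,\overline{\mathsf m}^{\,2}$ has no constant term. By \eqref{eq:limitstar}, its real part vanishes on the whole circle.

Choose a point $(a,b)$ of the circle at which $\mathsf m\neq0$. By Lemma \ref{lem:nested}, the function $\tau\mapsto(\mathsf s\,\overline{\mathsf m}^{\,2})(a,b+\tau)$ has a kink of non-zero strength. By \eqref{eq:limitstar}, its real part has a maximum at $0$. This contradicts Lemma \ref{lem:kink}(1), and completes the proof of Theorem \ref{thm:high}. \qed

\begin{remark}
Let $g\geq3$, let $\sigma$ be a non-separating simple closed curve and let $c>0$. Then the horoball $\{\el(\sigma,\cdot)<c\}$, where $\el$ denotes extremal length, is not convex.

To see this, take a horizontal Euclidean cylinder whose circumference is $c$ times its height. Cut each boundary circle into $2g-1$ equal arcs, and glue the top arcs to the bottom arcs by translations, in reverse cyclic order. Put the punctures on the arcs, and choose the marking so that $\sigma$ is the core curve. This gives a pair $(Y,\alpha)$ in which $\alpha$ has a single zero and $\el(\sigma,Y)=c$. For any $r>0$, the corresponding surface $X$ has $\el(\sigma,X)=e^{-2r}c$. Along the geodesic given by Theorem \ref{thm:high}, we have $\el(\sigma,Y_t)\leq e^{2d(X,Y_t)}\el(\sigma,X)<c$ for small $t\neq0$.
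\end{remark}

\section{Lower genus cases}\label{sec:low}

\subsection{A computation on the torus}

\begin{lem}\label{lem:torus}
Let $\CC/\Lambda$ be a torus of area $1$ with $\alpha=dz$, and let $y$ be a point with $2y\neq0$. There is an even elliptic function $f$, whose only poles are simple poles at $\pm y$, such that $\psi=f\,dz^2$ satisfies $\gamma(\psi)=0$ and $s(\psi)\neq0$.
\end{lem}

\begin{proof}
Let $f=c+1/(\wp-\wp(y))$, where the constant $c$ minimizes $\int|f|$. Then $\mu=\bar f/|f|$ has integral zero. So $\gamma(\psi)=0$ and $\mu=u_{\bar z}$. Since $\mu$ is even, we can take $u$ to be odd. Consider the even function
$$
h=u_z+\frac{f'}{2f}\,u .
$$
Away from the zeros and poles of $f$ we have $\mu_z=-\mu f'/2f$, so $h_{\bar z}=0$ there. Let $z_0$ be a point where $f$ has order $q\neq0$. As $u$ is H\"older continuous, $h-\frac q2u(z_0)/(z-z_0)$ is square-integrable near $z_0$, hence holomorphic. Thus $h$ is an even elliptic function with at most simple poles, located at the zeros and poles of $f$.

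Even elliptic functions are rational functions of $f$, so
$$
h=\beta f+\beta'/f+\beta''
$$
for some constants $\beta,\beta',\beta''$. If $f$ has a double zero, then $\beta'=0$, and we omit the terms involving $\beta'$ below. By Stokes' theorem,
$$
0<\int|f|=\int fu_{\bar z}=-\pi\sum_{z_0=\pm y}u(z_0)\operatorname{Res}_{z_0}f .
$$
Since $u$ is odd, $u(y)\neq0$. So $h$ has a pole at $y$, and $\beta\neq0$.

Next observe that $\bar\mu h=(\bar\mu u)_z$ and $\mu h=2\mu u_z-(\mu u)_z$. Integrating these two identities and using $\int\mu=0$, we find
$$
0=\beta\int\bar\mu f+\beta'\int\frac1{|f|},\qquad 2s(\psi)=\beta\int|f|+\beta'\int\frac\mu f .
$$
If $\beta'=0$, then $s(\psi)\neq0$ and we are done. Otherwise, since $\mu/f$ does not have constant argument,
$$
\Big|\beta'\int\frac\mu f\Big|<|\beta'|\int\frac1{|f|}=\Big|\beta\int\bar\mu f\Big|\leq|\beta|\int|f| .
$$
Again $s(\psi)\neq0$.
\end{proof}

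\subsection{Remaining cases}

Let $X\in\teich(S)$ and $r>0$.

Suppose first that $g=1$ and $n\geq2$. Define $Y$ as in Section \ref{sec:peaks}, and choose the origin of the torus $\overline Y$ so that two of the punctures are at $\pm y$. The differential of Lemma \ref{lem:torus} belongs to $Q(Y)$. By Corollary \ref{cor:criterion}, $Y$ is a peak for $X$.

Now suppose that $g=0$ and $n\geq5$, or that $g=2$. In the first case, let $F:\overline X\to\PP^1$ be an isomorphism and let $w_1,\dots,w_5$ be the images of five punctures. In the second, let $F$ be the hyperelliptic quotient map and let $w_1,\dots,w_5$ be five of its branch values. In both cases, a quadratic differential on $\PP^1$ with at most simple poles at the $w_j$, and no other poles, pulls back to an element of $Q(X)$.

Let $\Sigma_X\to\PP^1$ be the torus branched over $w_1,\dots,w_4$, and let $\widetilde X$ be the normalized fiber product of $\overline X$ and $\Sigma_X$ over $\PP^1$. It is a connected double cover of $\overline X$, unbranched over $X$. We puncture it at the preimages of the punctures of $X$. The holomorphic $1$--form of $\Sigma_X$ pulls back to a form $\alpha_{\widetilde X}$, which we scale to have area $1$. Its square descends to $X$.

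Stretch along this differential for time $r$. This turns $X$, $\widetilde X$ and $\Sigma_X$ into surfaces $Y$, $\widetilde Y$ and $\Sigma_Y$, with $d(X,Y)=r$, and all the covering maps remain holomorphic. Choose the origin of $\Sigma_Y$ above $w_1$, and let $\pm y\in\Sigma_Y$ be the two points above $w_5$.

The differential given by Lemma \ref{lem:torus} is even. It therefore descends to the sphere $\Sigma_Y/\pm$, where its only poles are at most simple poles at the five marked points. So it pulls back to some $\psi\in Q(Y)$. Let $\widetilde\psi$ be the lift of $\psi$ to $\widetilde Y$.

The function $\mu_{\widetilde\psi}$ and its primitive $u$ are pulled back from $\Sigma_Y$, up to constant factors. Hence $\gamma(\widetilde\psi)=0$ and $s(\widetilde\psi)\neq0$. Rotate $\psi$ so that $s(\widetilde\psi)<0$, and let $Y_t$ be the geodesic that it defines. Lifting is isometric, so Proposition \ref{prop:criterion} gives
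$$
d(X,Y_t)=d(\widetilde X,\widetilde Y_t)<r
$$
for all small $t\neq0$. Thus $Y$ is a peak for $X$.

Together with Theorem \ref{thm:high}, this covers every surface with $3g-3+n>1$. Theorem \ref{thm:peak} is proved, and Theorem \ref{thm:main} follows by Lemma \ref{lem:peak}.

\end{document}
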